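\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{problem}{Problem}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\PP{{\mathbf P}}
\def\EE{{\mathbf E}}

\title{\textbf{Shock waves in a reversible cellular automaton}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A deterministic reversible system with a conserved quantity is expected to follow, on large scales, the entropy solution of its Euler equation, although this solution is irreversible once shocks have formed. For reversible cellular automata this behavior has been observed numerically. We construct a one-dimensional cellular automaton with finitely many states and with a time-reversal symmetry for which it can be proved. For every initial density profile and for all macroscopic times, the particle density converges to the entropy solution of a conservation law with an explicit strictly convex flux, and the exceptional initial states have exponentially small probability. The collision rule is built from a Mealy automaton whose action graphs are expanders. The main step is a local form of the second law of thermodynamics, which holds for all Lipschitz test functions simultaneously.

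\vspace{0.1cm}\textit{2020 Mathematics Subject Classification}: 82C20, 37B15, 35L65, 05C48

\textit{Keywords}: hydrodynamic limit, entropy solution, reversible cellular automaton, Mealy automaton, expander.
\end{abstract}

\section{Introduction}

The Euler equation of a one-dimensional system with a conserved density $r$ is the conservation law
\begin{equation}\label{eqn:euler}
\partial_t r+\partial_x f(r)=0,
\end{equation}
where $f(r)$ is the current in equilibrium. If $f$ is nonlinear, solutions develop shocks and weak solutions are not unique. The microscopic dynamics is expected to select the entropy solution in the sense of Kruzhkov \cite{Kruzhkov}. Deriving such irreversible equations from deterministic reversible laws is a long-standing problem of statistical mechanics (see \cite{Spohn}).

The known derivations that remain valid after shocks use noise. Attractive particle systems were treated in \cite{Rezakhanlou,BGRS}, and a non-attractive system with strong additional random stirring in \cite{FritzToth}. The relative entropy method \cite{Yau,OVY} covers Hamiltonian systems with weak noise, but only while the solution is smooth. Without noise, Euler limits are known for integrable models, such as hard rods \cite{BDS} and the box-ball system \cite{CroydonSasada}, whose equations do not create shocks. Smooth solutions of the Euler equations have been obtained from a dilute gas of hard spheres \cite{DHM}, and the heat equation from a lattice system driven by chaotic maps \cite{CLO}. Deterministic traffic rules such as Rule~184 have shocks, but they are not invertible.

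The simplest setting for the problem is that of reversible cellular automata. Kim, H\"ubner, Garrahan and Doyon \cite{KHGD} found reversible automata with a nonlinear Euler equation, and their simulations agree with the entropy solution after shocks have formed. Some special step-like initial states of these automata were then treated exactly in \cite{HubnerKim}. As far as we know, convergence to the entropy solution for general initial profiles has not been proved for any reversible cellular automaton whose Euler equation creates shocks.

In this paper, we construct such an automaton. It describes a gas of resting and moving particles, with at most three particles in a cell. Every cell also holds a \textit{carrier}, a massless object with finitely many states that takes part in the collisions and travels with unit speed. In equilibrium the carriers are independent and uniformly distributed, and the current is
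\begin{equation}\label{eqn:flux}
f(r)=\tfrac{1}{12}\left(3r-6+\sqrt{(3r-2)^2+32}\right),\qquad 0\leq r\leq 3.
\end{equation}
Let $m_N(x,x';t)$ be $1/N$ times the number of particles in the cells between $Nx$ and $Nx'$ at time $\lfloor Nt\rfloor$. A sequence of initial particle configurations, indexed by $N$, has \textit{profile} $r_0$ if $m_N(x,x';0)\to\int_x^{x'}r_0$ for all $x<x'$. Our main result is the following.

\begin{theorem}\label{thm:main}
There is a reversible cellular automaton $F$ on $\Z$, with a finite alphabet and a time-reversal symmetry, that has the following property. Let $r_0:\R\to[0,3]$ be measurable, and let $r$ be the entropy solution of (\ref{eqn:euler}), (\ref{eqn:flux}) with initial value $r_0$. Take any sequence of initial particle configurations with profile $r_0$, and let $\mathbb P$ be the uniform product measure on the initial carriers. Then for all $A,\delta>0$ there exists $\gamma>0$ such that, for all large $N$,
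\begin{equation}\label{eqn:main}
\mathbb P\left(\sup_{-A\leq x<x'\leq A,\ 0\leq t\leq A}\Big|m_N(x,x';t)-\int_x^{x'}r(\cdot,t)\Big|\geq\delta\right)\leq e^{-\gamma N}.
\end{equation}
\end{theorem}

The difficulty specific to a finite alphabet is a shortage of randomness. A space-time region of diameter $N$ contains about $N^2$ collisions, and all of them are determined by $O(N)$ initial bits. So the collisions are far from independent, and the same bits have to be used again and again. Expanders are a classical tool for recycling random bits \cite{IZ,INW}. We need expanders that a carrier can apply while it moves through the gas, and we take them from the Mealy automata of Bondarenko, Grigorchuk and Vdovina \cite{BGV}, which come from the lattices of \cite{RSV}.

The proof follows the Shannon entropy of the particles in a moving window. If the gas near the ends of the window is in local equilibrium conditionally on the interior, then entropy enters at least at the thermodynamic rate. If it is not, the inflow may fall short by a bounded amount per step, but then the expander creates more entropy than is missing. This gives a local second law. To identify the limit we adapt the argument of De Lellis, Otto and Westdickenberg \cite{DOW}, who showed that a single entropy inequality suffices when the flux is strictly convex (see also \cite{Panov,CaoChen}). For the stochastic exclusion process, microscopic entropy was related to the entropy condition by Jensen and Varadhan \cite{Varadhan}.

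Our automaton is designed for the proof. Its alphabet is large, and we do not claim that the number of particles is its only conserved quantity. The small automata of \cite{KHGD} remain out of reach.

\begin{problem}
Does the analog of Theorem~\ref{thm:main}, for initial states in local equilibrium, hold for the three-state gate number $996$ of \cite{KHGD}?
\end{problem}

The plan of the paper is as follows. Section~2 constructs the Mealy automaton used in the collisions, and Section~3 defines the cellular automaton. In Section~4 we estimate the entropy created by one carrier. Section~5 proves the local second law. In the last section we deduce Theorem~\ref{thm:main}.

\section{Stirring automata}

In this section, we build a Mealy automaton that mixes words of any length at a uniform rate, while preserving the mass of each letter.

\vspace{0.2cm}
\textbf{Mealy automata.}
A \textit{Mealy automaton} $M$ with a finite state set $Q$ over a finite alphabet $\Sigma$ is a set of transitions $c\xrightarrow{\sigma/\sigma'}c'$, one for each $(c,\sigma)\in Q\times\Sigma$. Started in the state $c$, it reads a word $X\in\Sigma^n$ from left to right and writes a word $c(X)\in\Sigma^n$. Its \textit{averaging operator} on $\ell^2(\Sigma^n)$ is
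\[
(P_M\phi)(X)=\frac1{|Q|}\sum_{c\in Q}\phi(c(X)).
\]

\begin{definition}
An automaton is \textit{bireversible} if every value of each of the pairs $(c,\sigma)$, $(c,\sigma')$, $(c',\sigma)$, $(c',\sigma')$ occurs in exactly one transition. It is \textit{symmetric} if there is an involution $c\mapsto\bar c$ of $Q$ such that $c\xrightarrow{\sigma/\sigma'}c'$ is a transition if and only if $\bar c'\xrightarrow{\sigma'/\sigma}\bar c$ is.
\end{definition}

Each state of a bireversible automaton permutes $\Sigma^n$. In the \textit{series connection} of a list of automata, a letter passes through the automata in turn, and the state is the tuple of their states. The averaging operators are then multiplied. A series connection of bireversible automata is bireversible. If the automata are symmetric and the list is a palindrome, the series connection is symmetric: the involution reverses the tuple and puts a bar on each entry.

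\vspace{0.2cm}
\textbf{An expanding automaton on three letters.}
We use the case $q=3$ of the construction in \cite[Theorem~2 and Sections~4--6]{BGV}. A word over a set with an involution $b\mapsto b^{-1}$ is \textit{reduced} if it has no subword $bb^{-1}$.

\begin{theorem}[\cite{BGV}]\label{thm:BGV}
There are four-element sets $V,U$ with fixed-point-free involutions, and a set $W\subset V\times U\times U\times V$ of square tiles, listed by their left, top, bottom and right colors, with the following properties.
\begin{enumerate}
\item[(1)] If $(a,b,c,d)\in W$, then $(a^{-1},c,b,d^{-1})\in W$ and $(d,b^{-1},c^{-1},a)\in W$.
\item[(2)] Every choice of colors for two adjacent sides is realized by exactly one tile.
\item[(3)] Let $n\geq1$. For each $a\in V$ and each reduced word in $U^n$, take the row of tiles with left color $a$ and this top word, and join the top word to the bottom word. The resulting $4$-regular graph on reduced words is a connected non-bipartite Ramanujan graph. That is, its adjacency operator has norm at most $2\sqrt3$ on functions with zero mean.
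\end{enumerate}
\end{theorem}

The next lemma removes the restriction to reduced words.

\begin{lemma}\label{lem:three}
There is a symmetric bireversible automaton $M_0$ over $\{1,2,3\}$ such that, for every $n$, the operator $P_{M_0}$ has norm at most $\sqrt3/2$ on functions on $\{1,2,3\}^n$ with zero mean.
\end{lemma}
\begin{proof}
Number the three perfect matchings of the complete graph on $U$. For a reduced word $bb'$, let its \textit{digit} be the number of the matching that contains $\{b^{-1},b'\}$. Either letter, together with any digit, determines the other letter. The words $bb'$ and $b'^{-1}b^{-1}$ have the same digit.

By (1) and (2), the top word of a row of two tiles is reduced if and only if its bottom word is reduced. Take $W$ as the state set. For each row $ww'$ with reduced top word, include the transition $w\xrightarrow{i/i'}w'$, where $i$ and $i'$ are the digits of the top and bottom words. One tile and one digit determine two adjacent sides of the other tile, so the automaton is bireversible. The half-turn $(a,b,c,d)\mapsto(d^{-1},c^{-1},b^{-1},a^{-1})$ preserves $W$ by (1) and makes the automaton symmetric.

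Recording the first letter and the successive digits identifies the reduced words of length $n+1$ with $U\times\{1,2,3\}^n$. Use the uniform probability measures, and let $\iota$ be the isometry that regards a function of the digits as a function of the word. A uniform initial tile has independent uniform left and top colors. Hence $P_{M_0}=\frac14\iota^*\mathcal A\iota$, where $\mathcal A$ is the adjacency operator in (3) for words of length $n+1$.
\end{proof}

\vspace{0.2cm}
\textbf{Stirring with conservation of mass.}
From now on,
\[
\Sigma=\{(v,u): v\in\{0,1\},\ u\in\{0,1,2,3,4\}\}.
\]
The value $v=1$ means a moving particle, and a value $u\neq0$ means a resting particle of color $u$. The \textit{mass} $|\sigma|$ of a letter is its number of particles. There are $1$, $5$ and $4$ letters of mass $0$, $1$ and $2$, respectively. A \textit{mass class} in $\Sigma^n$ is obtained by prescribing the mass of each letter. Let $\Pi$ be the orthogonal projection that averages over mass classes.

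\begin{proposition}\label{prop:stirrer}
There is a symmetric bireversible automaton $M_1$ over $\Sigma$ such that $|\sigma'|=|\sigma|$ in every transition, and $\|P_{M_1}-\Pi\|\leq1/2$ on $\ell^2(\Sigma^n)$ for every $n$.
\end{proposition}
\begin{proof}
For each triple $\tau\subset\Sigma$ of letters of equal mass, let $M_\tau$ act as $M_0$ on the letters of $\tau$, and copy every other letter without changing its state. This automaton is symmetric and bireversible. Let $\pi_\tau$ be the projection on $\ell^2(\Sigma)$ that averages over $\tau$ and keeps the other values. By Lemma~\ref{lem:three},
\[
\|P_{M_\tau}^k-\pi_\tau^{\otimes n}\|\leq(\sqrt3/2)^k .
\]
Let $\pi$ average over letters of equal mass, so that $\Pi=\pi^{\otimes n}$. The range of $\pi$ is the intersection of the ranges of the $\pi_\tau$. Multiply all the $\pi_\tau$ in some order and then in the opposite order. The powers of this product converge to $\pi$. So there is a palindrome $\tau_1,\ldots,\tau_m$ with $\pi_{\tau_1}\cdots\pi_{\tau_m}=\pi+E$, where $\pi E=E\pi=0$ and $\|E\|\leq1/4$. Splitting each tensor factor into the range and the kernel of $\pi$, we get $\|(\pi+E)^{\otimes n}-\Pi\|\leq1/4$. Choose $k$ with $m(\sqrt3/2)^k\leq1/4$, and connect $M_{\tau_1},\ldots,M_{\tau_m}$ in series, each repeated $k$ times.
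\end{proof}

Let $M$ be the series connection of $120$ copies of $M_1$. In the rest of the paper $Q$ is the state set of $M$.

\section{The cellular automaton}

In this section, we define the dynamics and rewrite it in coordinates that follow the carriers.

\begin{definition}
The cell $x\in\Z$ holds a carrier $c(x)\in Q$, a letter $\sigma(x)=(v(x),u(x))\in\Sigma$, and a bit $w(x)$, which records a moving particle at the point $x+\frac12$. We put $F=\mathsf S\mathsf C$, where:
\begin{enumerate}
\item The \textit{collision} $\mathsf C$ replaces $(c,\sigma)$ by $(c',\sigma')$ in every cell, where $c\xrightarrow{\sigma/\sigma'}c'$ in $M$.
\item The \textit{streaming} $\mathsf S$ shifts the carriers by $1$ and the moving particles by $\frac12$. It sends $c(x)$ to $c(x+1)$, $v(x)$ to $w(x)$, and $w(x)$ to $v(x+1)$, and it keeps $u(x)$.
\end{enumerate}
\end{definition}

Both maps are invertible cellular automata that conserve particles. Let $\mathsf R$ reflect the line at $0$ and replace each carrier $c$ by $\bar c$. Then $\mathsf{RSR}=\mathsf S^{-1}$, and $\mathsf{RCR}=\mathsf C^{-1}$ because $M$ is symmetric. Therefore $\Theta=\mathsf{RC}$ satisfies
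\[
\Theta^2=\mathrm{id},\qquad \Theta F\Theta=F^{-1}.
\]
This is the time-reversal symmetry in Theorem~\ref{thm:main}. We write $c(x,t),\sigma(x,t),\ldots$ for the configuration after $t$ steps.

\vspace{0.2cm}
\textbf{Rows.}
The carrier that starts at $-n$ moves along the line $t=x+n$. For $x\geq-n$ put
\[
c_n(x)=c(x,x+n),\qquad \xi_n(2x)=v(x,x+n),\qquad \xi_n(2x+1)=u(x,x+n).
\]
We call $\xi_n$ the $n$th \textit{row}, and its coordinates \textit{slots}. The dynamics says that
\begin{equation}\label{eqn:row}
c_n(x)\xrightarrow{\ (\xi_n(2x),\,\xi_n(2x+1))\ /\ (\xi_{n+1}(2x+2),\,\xi_{n+1}(2x+1))\ }c_n(x+1)
\end{equation}
is a transition of $M$. Thus $M$, started in the state $c_n(a)$, turns the slots $[2a,2b)$ of row $n$ into the slots $[2a+1,2b+1)$ of row $n+1$. In each row, the \textit{input pairs} $\{2x,2x+1\}$, which we also call \textit{sites}, are the letters to be read. The \textit{output pairs} $\{2x+1,2x+2\}$ are the letters that have just been written.

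Fix the initial particles. Let $\mathcal F_n$ be the $\sigma$-algebra generated by the initial carriers $c(x,0)$ with $x>-n$.

\begin{lemma}\label{lem:fresh}
The row $\xi_n$ is $\mathcal F_n$-measurable. For each $x\geq-n$, the carrier $c_n(x)$ is $\mathcal F_{n+1}$-measurable, and under $\mathbb P$ it is uniform conditionally on $\mathcal F_n$.
\end{lemma}
\begin{proof}
Measurability follows from (\ref{eqn:row}) by induction on the time $x+n$. Given $\xi_n$, the map $c_n(-n)\mapsto c_n(x)$ is a bijection, since $M$ is bireversible. Finally, $c_n(-n)=c(-n,0)$ is independent of $\mathcal F_n$.
\end{proof}

Conservation of particles allows us to define a \textit{height function} by $g(0,0)=0$ and
\[
g(x+1,t)-g(x,t)=|\sigma(x,t)|+w(x,t),\qquad g(x,t+1)-g(x,t)=-w(x-1,t).
\]
Let $\rho^\ell(x,n)$ be the average mass, and $J^\ell(x,n)$ the average number of moving particles, over the sites $x,\ldots,x+\ell-1$ of row $n$. Let $h^\ell(x,n)$ be the average of $g(x',x'+n)$ over the same sites $x'$. For $x+n\geq1$ we have
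\begin{equation}\label{eqn:height}
h^\ell(x+1,n)-h^\ell(x,n)=\rho^\ell(x,n),\qquad h^\ell(x,n)-h^\ell(x,n-1)=-J^\ell(x,n).
\end{equation}
A unit change of $x$ or $n$ changes $\rho^\ell$ by at most $2/\ell$. A unit change of $x$ changes $J^\ell$ by at most $1/\ell$.

\vspace{0.2cm}
\textbf{Equilibrium.}
For $z>0$, let $\mu_z$ be the probability measure on $\Sigma$ proportional to $z^{|\sigma|}$. Under $\mu_z$ the two slots are independent, and the mean mass is
\[
\rho=j+\frac{4j}{1+3j},\qquad\mbox{where}\quad j=\frac z{1+z}
\]
is the mean of $v$. We regard $j$, the entropy $s$ of $\mu_z$, and the entropy $q$ of its $v$-marginal as functions of $\rho$. They extend continuously to $[0,2]$. The function $j$ is strictly convex, $s$ is strictly concave, and
\begin{equation}\label{eqn:pair}
s'=-\log z,\qquad q'=s'j',\qquad f(\rho+j(\rho))=j(\rho).
\end{equation}
The last identity is obtained by solving $r=2j+4j/(1+3j)$ for $j$.

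Define the \textit{$z$-cost} of a slot as minus the logarithm of the probability of its value under $\mu_z$. A family of sites with average mass $\rho$ has average cost $s_z(\rho)$, and a family of $v$-slots with average occupation $J$ has average cost $q_z(J)$, where
\[
s_z(\rho)=\log\big((1+z)(1+4z)\big)-\rho\log z,\qquad q_z(J)=\log(1+z)-J\log z .
\]
The difference $G_z(\rho)=s_z(\rho)-s(\rho)$ is the relative entropy of the equilibrium of density $\rho$ with respect to $\mu_z$. Passing to $v$-marginals and using Pinsker's inequality gives
\begin{equation}\label{eqn:pinsker}
2\Big(j(\rho)-\frac z{1+z}\Big)^2\leq q_z(j(\rho))-q(\rho)\leq G_z(\rho).
\end{equation}

\section{Entropy production and sparse sets}

In this section, we show that a carrier creates a large amount of entropy when the word it reads or writes is concentrated on a sparse set. We write $H$ for Shannon entropy, with natural logarithms.

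\begin{definition}
A subset of a finite set is \textit{$\eta$-sparse} for a partition if it has density at most $\eta$ in every class of the partition.
\end{definition}

\begin{lemma}\label{lem:production}
Let $(X,c)\in\Sigma^n\times Q$ have any joint distribution. Put $X'=c(X)$ and $d=\log|Q|-H(c\mid X)$. If $B,B'\subset\Sigma^n$ are $\eta$-sparse for the mass classes, then
\[
H(X')-H(X)\geq10\big(\Pr(X\in B)+\Pr(X'\in B')\big)-120|Q|\eta-2d .
\]
\end{lemma}
\begin{proof}
First consider $M_1$, with its state set $Q_1$, in place of $M$. We claim that then
\begin{equation}\label{eqn:onestep}
H(X')-H(X)\geq\tfrac16\Pr(X\in B)-\eta-2d .
\end{equation}
Let $p,p'$ be the laws of $X,X'$, and put $d'=\log|Q_1|-H(c\mid X')$. The pairs $(X,c)$ and $(X',c)$ determine each other, so $H(X')-H(X)=d'-d$. The numbers $d$ and $d'$ are the relative entropies of the law of $(X,c)$ with respect to the measures $p(x)/|Q_1|$ and $p'(c(x))/|Q_1|$. Relative entropy dominates the squared $\ell^2$-distance between square roots. Hence the triangle inequality gives
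\[
2(d+d')\geq\frac1{|Q_1|}\sum_{x,c}\Big(\sqrt{p(x)}-\sqrt{p'(c(x))}\Big)^2
=2-2\big\langle P_{M_1}^*\sqrt p,\sqrt{p'}\big\rangle\geq1-\|P_{M_1}^*\sqrt p\|^2 .
\]
We have $P_{M_1}\Pi=\Pi P_{M_1}=\Pi$. By Proposition~\ref{prop:stirrer}, the right side is at least $\frac34\theta^2$, where $\theta=\|\sqrt p-\Pi\sqrt p\|$. Since $\Pi\sqrt p$ is constant on mass classes, $\sqrt{p(B)}\leq\theta+\sqrt\eta$. So $\theta^2\geq p(B)/2-\eta$, and (\ref{eqn:onestep}) follows from $d'-d\geq\frac38\theta^2-2d$.

Now let $c=(c_1,\ldots,c_{120})\in Q$, and let $X=X_0,X_1,\ldots,X_{120}=X'$ be the intermediate words. The numbers $d_i=\log|Q_1|-H(c_i\mid X_{i-1})$ have sum at most $d$, because $X_{i-1}$ is a function of $X,c_1,\ldots,c_{i-1}$. The union of all possible images of $B$ after $i$ stages is $|Q|\eta$-sparse, and contains $X_i$ whenever $X\in B$. The same holds for the preimages of $B'$ under the remaining stages, whenever $X'\in B'$. Summing (\ref{eqn:onestep}) over the stages gives
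\[
H(X')-H(X)\geq20\max\big(\Pr(X\in B),\Pr(X'\in B')\big)-120|Q|\eta-2d. \qedhere
\]
\end{proof}

A carrier only mixes particles within a pair of slots. The next lemma combines the input pairs and the output pairs in order to detect any failure of equilibrium in blocks of $K$ sites. It is important that it loses no factor depending on $K$.

Consider $m$ blocks of $K$ consecutive sites, and three partitions of the set $(\Sigma^K)^m$ of their configurations. The partition $\mathcal P$ prescribes the total mass of each block. The partition $\mathcal P_1$ prescribes the mass of each input pair. The partition $\mathcal P_2$ prescribes the mass of each output pair inside a block, and the values of the first and last slots of each block.

\begin{lemma}\label{lem:split}
For all $K\geq1$ and $\alpha,\eta>0$, the following holds for large $m$. Every set that is $e^{-\alpha m}$-sparse for $\mathcal P$ is a union $B^1\cup B^2$, where $B^i$ is $\eta$-sparse for $\mathcal P_i$.
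\end{lemma}
\begin{proof}
Let $\pi_0,\pi_1,\pi_2$ be the averaging projections of $\mathcal P,\mathcal P_1,\mathcal P_2$ for one block. Moves within the classes of $\mathcal P_1$ and $\mathcal P_2$ can shift a particle to an adjacent empty slot, and can change the color of a resting particle. So they connect any two configurations of a block with the same mass, and $(\pi_1\pi_2)^k\to\pi_0$. Fix $k$ such that $(\pi_1\pi_2)^k\leq e^{\alpha/2}\pi_0$ entry by entry.

Start with the given set. As long as what is left of it has positive density at most $\eta$ in some class of some $\mathcal P_i$, move its part in this class to $B^i$. No class is used twice, so $B^i$ is $\eta$-sparse for $\mathcal P_i$. The indicator $\chi$ of the final remainder satisfies $\pi_i^{\otimes m}\chi\geq\eta\chi$ for $i=1,2$. Therefore
\[
\eta^{2k}\chi\leq\big((\pi_1\pi_2)^k\big)^{\otimes m}\chi\leq e^{\alpha m/2}\pi_0^{\otimes m}\chi\leq e^{-\alpha m/2},
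\]
and $\chi=0$ for large $m$.
\end{proof}

\section{The local second law}

In this section, we prove an entropy inequality for the block averages $\rho^\ell$, with test functions that may depend on the trajectory.

Let $N$ run through an infinite set of integers. For each $N$, fix an initial particle configuration and an event $\mathcal E_N$ with $\log\mathbb P(\mathcal E_N)=o(N)$. All probabilities, expectations and entropies in this section refer to
\[
\PP=\mathbb P(\,\cdot\mid\mathcal E_N).
\]
By a \textit{rectangle} we mean a set $\Omega=[x_0,x_1]\times[y_0,y_1]$ with rational corners, nonempty interior and $x_0+y_0>0$. Choose a lattice point $(x,n)\in N\Omega$ uniformly, and look at the row $\xi_n$ from the site $x$. After passing to a subsequence, we assume that for every rectangle the finite-dimensional distributions of this random sequence converge. The limits are invariant under the shift by one site.

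Given $\ell$, let $\rho_N(x,y)$ and $J_N(x,y)$ be the values of $\rho^\ell$ and $J^\ell$ at $(\lfloor Nx\rfloor,\lceil Ny\rceil)$. Define
\[
\mathcal D_{N,\ell}(\Omega)=\iint_\Omega|J_N-j(\rho_N)|+\sup_\psi\iint_\Omega\big(s(\rho_N)\,\partial_y\psi+q(\rho_N)\,\partial_x\psi\big),
\]
where $\psi$ ranges over the nonnegative $1$-Lipschitz functions on $\R^2$ supported in $\Omega$. Both terms are nonnegative. The first measures the deviation of the current from its equilibrium value. The second measures the failure of the inequality $\partial_ys+\partial_xq\geq0$.

\begin{theorem}\label{thm:second}
For every rectangle $\Omega$ and every $\delta>0$, there is $\ell\geq1/\delta$ such that $\limsup_N\EE\,\mathcal D_{N,\ell}(\Omega)\leq\delta$.
\end{theorem}

\textbf{Choice of scales.}
Fix $\Omega$ and $0<\varepsilon<1/5$. The constants in $O(\cdot)$ are absolute throughout this section. Put $\kappa=2+2\log(1/\varepsilon)$ and $\eta=\varepsilon/(120|Q|)$. We make the following choices in order.

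\begin{enumerate}
\item Choose a finite set $Z\subset[\varepsilon^2,\varepsilon^{-2}]$ with $\min_{z\in Z}G_z(\rho)<\varepsilon$ for all $\rho\in[0,2]$. This is possible by compactness: $G_z$ is convex and vanishes at the density of $\mu_z$, and both $G_{\varepsilon^2}(0)$ and $G_{\varepsilon^{-2}}(2)$ are at most $5\varepsilon^2$. For $z\in Z$, the number $|\log z|$ and all $z$-costs of slots are at most $\kappa$.

\item Choose $C_\varepsilon\geq\kappa$ such that $|\phi(\rho)-\phi(\rho')|\leq\varepsilon+C_\varepsilon|\rho-\rho'|$ whenever $\phi$ is $s$, $q$, or $G_z$ with $z\in Z$. Choose an integer $R\geq C_\varepsilon/\varepsilon$.

\item For a multiple $\ell$ of $K$, define the oscillation
\[
\omega(x,n)=\frac K\ell\sum_{i=0}^{\ell/K-1}\big|\rho^K(x+iK,n)-\rho^\ell(x,n)\big| .
\]
Choose $K$ so large that, for every such $\ell$, the average of $\EE\,\omega$ over $N\Omega$ has limit at most $\varepsilon/C_\varepsilon$. This is possible by the $L^1$ ergodic theorem for the limiting stationary sequence. By Stirling's formula we can also require that, for every integer $K\rho\in[0,2K]$, at least $e^{K(s(\rho)-\varepsilon)}$ configurations of $K$ sites have mass $K\rho$.

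\item Choose a multiple $L$ of $K$ so large that $\log\big((2L+1)|Z|^2\big)\leq\varepsilon L$, and that Lemma~\ref{lem:split} holds with $m=2L/K$ and $\alpha=\varepsilon K/2$. Put $\ell=RL$.
\end{enumerate}

We now write $\rho,J$ for $\rho^\ell,J^\ell$. If $(x,n)$ moves by $O(L)$, then $\rho$ changes by $O(1/R)$, and so $s(\rho)$, $q(\rho)$ and $G_z(\rho)$ change by $O(\varepsilon)$. We refer to this as \textit{slow variation}.

\vspace{0.2cm}
\textbf{Moving windows.}
Let $\mathcal X$ be the set of integers from $\lfloor Nx_0\rfloor$ to $\lceil Nx_1\rceil$. Put $n_0=\lfloor Ny_0\rfloor$, let $n_1$ be the least element of $n_0+L\Z$ with $n_1\geq Ny_1$, and put $T=n_1-n_0$. The elements of $n_0+L\Z$ are called \textit{checkpoints}. Sums over $n$ are taken over $n_0<n\leq n_1$ unless stated otherwise. All points used below are within $O(\ell)$ of $N\Omega$, so the rows are defined there for large $N$.

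A \textit{path based at $a\in\mathcal X$} is a sequence $b_{n_0},\ldots,b_{n_1}$ in $\mathcal X$ with the following properties: $b_n\geq a$; $b_{n_0}=b_{n_1}=a$; the values at consecutive checkpoints differ by at most $L$; and the other values are obtained by linear interpolation and rounding down. In particular, $|b_n-b_{n-1}|\leq1$. A \textit{random path} is a path that is a measurable function of the initial carriers. It is allowed to depend on the future.

Let $z(x,n)$ be the least minimizer of $G_z(\rho(x,n))$ in $Z$. If $n'$ is the last checkpoint with $n'<n$, put
\[
z_n^-=z(a-\ell,n'),\qquad z_n^+=z(b_{n'},n').
\]
We write $\rho_n^-,J_n^-,\omega_n^-$ for the values of $\rho,J,\omega$ at $(a-\ell,n)$, and $\rho_n^+,J_n^+,\omega_n^+$ for their values at $(b_n,n)$. By slow variation,
\begin{equation}\label{eqn:match}
G_{z_n^\pm}(\rho_n^\pm)=O(\varepsilon).
\end{equation}
The thermodynamic inflow of entropy into the region between $a$ and $b_n$ is represented by
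\[
\Phi_n=(b_n-b_{n-1})\,s_{z_n^+}(\rho_n^+)-q_{z_n^+}(J_n^+)+q_{z_n^-}(J_n^-).
\]

\begin{proposition}\label{prop:balance}
For large $N$, every $a\in\mathcal X$ and every random path based at $a$ satisfy
\[
\EE\sum_n\Big(\Phi_n+\tfrac12\big(J_n^+-j(\rho_n^+)\big)^2\Big)\leq O(\varepsilon T)+2C_\varepsilon\,\EE\sum_n(\omega_n^-+\omega_n^+).
\]
\end{proposition}
\begin{proof}
Let $Y$ record the whole path and all the numbers $z_n^\pm$. It takes at most $((2L+1)|Z|^2)^{T/L}$ values, so $H(Y)\leq\varepsilon T$. For a set $S$ of slots of one row that is determined by $Y$, let $H[S]$ be the entropy of their values conditionally on $Y$. We use $H[S\mid S']$ in the same way. In row $n$ consider the windows
\[
I_{n,l}=\big[\,2(a-l),\ 2(b_n+l)\,\big),\qquad W_{n,l}=\big[\,2(a-l)+1,\ 2(b_{n-1}+l)+1\,\big),\qquad 0\leq l\leq\ell .
\]
By (\ref{eqn:row}), the carrier $c_n(a-l)$ turns $I_{n,l}$ into $W_{n+1,l}$. We follow the entropy along the sequence $I_{n_0,l},W_{n_0+1,l},I_{n_0+1,l},\ldots,I_{n_1,l}$, and average over $l=1,\ldots,\ell$.

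\vspace{0.1cm}
\textit{Step 1: moving the ends of the window.}
In row $n$, give the slots below $2a$ their $z_n^-$-costs, and the slots from $2b_n$ on their $z_n^+$-costs. Let $e(S)$ be the total cost of a set $S$ of such slots. The difference $\EE\,e(S)-H[S\mid S']$ is a conditional relative entropy, so it is nonnegative. For $1\leq l\leq\ell$ put
\[
D_{n,l}=\EE\,e(I_{n,l}\setminus I_{n,l-1})-H[I_{n,l}\mid I_{n,l-1}],\qquad \Delta_n=\frac1\ell\sum_{l=1}^\ell D_{n,l}.
\]
Write $I=I_{n,l}$ and $W=W_{n,l}$. We have $I_{n,l-1}\subset I\cap W$. The chain rule and the nonnegativity just mentioned give
\[
H[I]-H[I\cap W]\geq\EE\,e(I\setminus W)-D_{n,l},\qquad H[W]-H[I\cap W]\leq\EE\,e(W\setminus I).
\]
In passing from $W$ to $I$, we add the $v$-slot of the site $a-l$ at the left end. At the right end there are three cases.
\begin{itemize}
\item If $b_n-b_{n-1}=1$, we add the $u$-slot of the site $b_n+l-1$.
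\item If $b_n-b_{n-1}=0$, we remove the $v$-slot of the site $b_n+l$.
\item If $b_n-b_{n-1}=-1$, we remove the site $b_n+l$ and the $v$-slot of the next site.
\end{itemize}
In each case the average of $e(I\setminus W)-e(W\setminus I)$ over $l$ is $\Phi_n+O(\kappa/\ell)$. Hence
\begin{equation}\label{eqn:ends}
\frac1\ell\sum_{l=1}^\ell\big(H[I_{n,l}]-H[W_{n,l}]\big)\geq\EE\,\Phi_n-\Delta_n-O(\varepsilon).
\end{equation}

\textit{Step 2: the loss $\Delta_n$ is carried by sparse sets.}
For $1\leq i\leq R$, call $I_{n,iL}\setminus I_{n,(i-1)L}$ the $i$th \textit{layer}, and $I_{n,(i-1)L}$ its \textit{core}. The layer has $L$ sites on each side of the core, and we cut it into $2L/K$ blocks of $K$ sites. Fix a value of $Y$, and let $p$ be the conditional law of the configuration on $I_{n,iL}$. Partition these configurations according to their core and the masses of their blocks, and let $\bar p$ be the average of $p$ over the classes. The set
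\[
B_{n,i}=\{p>e^{\varepsilon L}\bar p\}
\]
is $e^{-\varepsilon L}$-sparse for this partition. It depends on the value of $Y$, and we write $\PP(B_{n,i})$ for the probability that the actual configuration belongs to the set for the actual $Y$.

Let $\mu$ be the measure $\exp(-e)$ on the configurations of the layer. It depends only on the block masses. Since the conditional probability of the block masses given the core is at most $1$,
\[
\sum_{(i-1)L<l\leq iL}D_{n,l}=\EE\log\frac{p(\mathrm{layer}\mid\mathrm{core})}{\mu(\mathrm{layer})}\leq\EE\log\frac p{\bar p}-\EE\log\mu(\mbox{block masses}).
\]
We have $p\leq10^{2L}\bar p$, so the first term on the right is at most $\varepsilon L+5L\,\PP(B_{n,i})$. By the choice of $K$, a block of density $\rho'$ on the side $\pm$ contributes at most
\[
K\big(G_{z_n^\pm}(\rho')+\varepsilon\big)\leq K\big(O(\varepsilon)+C_\varepsilon|\rho'-\rho_n^\pm|\big)
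\]
to the second term, where we used (\ref{eqn:match}). Summing over the layers, we get
\begin{equation}\label{eqn:loss}
\Delta_n\leq5\beta_n+O(\varepsilon)+C_\varepsilon\EE(\omega_n^-+\omega_n^+),\qquad\mbox{where}\quad\beta_n=\frac1R\sum_{i=1}^R\PP(B_{n,i}).
\end{equation}

\textit{Step 3: the same sets force entropy production.}
Apply Lemma~\ref{lem:split} separately for each value of $Y$ and of the core. This gives $B_{n,i}=B_{n,i}^1\cup B_{n,i}^2$. We take these sets to be empty for $i=0$ and for $n=n_0$.

Let $iL<l\leq(i+1)L$ with $0\leq i<R$. Both $I_{n,l}$ and $W_{n,l}$ contain $I_{n,iL}$. Read $I_{n,l}$ as a word of input pairs. Each of its mass classes is a disjoint union of sets in which the $i$th layer runs through a class of $\mathcal P_1$ and all other slots are fixed. So the condition $B^1_{n,i}$ defines an $\eta$-sparse set of words on $I_{n,l}$. In the same way, $B^2_{n,i}$ defines an $\eta$-sparse set of words on $W_{n,l}$, read in output pairs. Apply Lemma~\ref{lem:production} conditionally on $Y$. For $n_0\leq n<n_1$ it gives
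\begin{equation}\label{eqn:gain}
H[W_{n+1,l}]-H[I_{n,l}]\geq10\big(\PP(B^1_{n,i})+\PP(B^2_{n+1,i})\big)-\varepsilon-2d_{n,l},
\end{equation}
where $d_{n,l}=\log|Q|-H\big(c_n(a-l)\,\big|\,\xi_n|_{I_{n,l}},Y\big)$.

The measure $\PP(\,\cdot\mid Y=y)$ has relative entropy $-\log\mathbb P(\mathcal E_N\cap\{Y=y\})$ with respect to $\mathbb P$. By Lemma~\ref{lem:fresh} and the chain rule, this number is at least the sum over $n$ of the mean relative entropies of $c_n(a-l)$, given $\mathcal F_n$ and $Y=y$, with respect to the uniform law. Conditioning on $\xi_n|_{I_{n,l}}$ instead of $\mathcal F_n$ can only decrease these terms. Averaging over $y$, we obtain
\begin{equation}\label{eqn:budget}
\sum_{n_0\leq n<n_1}d_{n,l}\leq H(Y)-\log\mathbb P(\mathcal E_N)\leq2\varepsilon T
\end{equation}
for large $N$.

\vspace{0.1cm}
\textit{Step 4: the balance.}
The last window has at most $2\ell$ sites, so $H[I_{n_1,l}]-H[I_{n_0,l}]\leq5\ell$, which is less than $\varepsilon T$ for large $N$. Average (\ref{eqn:gain}) over $l$, sum it and (\ref{eqn:ends}) over $n$, and use (\ref{eqn:budget}). The terms with $i=R$ and the terms $\PP(B^1_{n_1,i})$ do not occur in (\ref{eqn:gain}), which costs $O(T/R+1)$. Therefore
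\[
\sum_n\big(\EE\,\Phi_n-\Delta_n+10\beta_n\big)\leq O(\varepsilon T).
\]
By (\ref{eqn:loss}), the gain pays for the loss twice:
\[
\sum_n\big(\EE\,\Phi_n+\Delta_n\big)\leq O(\varepsilon T)+2C_\varepsilon\,\EE\sum_n(\omega_n^-+\omega_n^+).
\]

It remains to bound $\Delta_n$ from below. Put $\theta=z_n^+/(1+z_n^+)$. The number $\ell\Delta_n$ is at least the relative entropy, given $Y$, of the $v$-slots of the sites $b_n,\ldots,b_n+\ell-1$ with respect to independent Bernoulli variables with mean $\theta$. For such variables, Hoeffding's inequality shows that $\exp(\ell(J_n^+-\theta)^2)$ has mean at most $3$. The variational formula for relative entropy gives $\EE(J_n^+-\theta)^2\leq\Delta_n+(\log3)/\ell$. By (\ref{eqn:pinsker}) and (\ref{eqn:match}), it follows that $\frac12\EE(J_n^+-j(\rho_n^+))^2\leq\Delta_n+O(\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
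Let $\langle\cdot\rangle$ denote the average over $x\in\mathcal X$ and $n_0<n\leq n_1$. For a bounded function, a shift of $x$ by $\ell$ changes this average by $o(1)$.

First apply Proposition~\ref{prop:balance} to the constant paths $b_n=a$. Then $\Phi_n$ is the difference of the values, at $x=a-\ell$ and $x=a$, of the bounded function $q_{z(x,n')}(J(x,n))$. Its average over $a$ is $o(1)$. By the choice of $K$, for large $N$,
\begin{equation}\label{eqn:oneblock}
\EE\big\langle(J-j(\rho))^2\big\rangle=O(\varepsilon).
\end{equation}
This controls the first term of $\mathcal D_{N,\ell}(\Omega)$.

The second term depends on finitely many initial carriers. For each of their values, choose a function $\psi$ that attains the supremum up to $\varepsilon|\Omega|$, and put $\varphi(x,n)=\frac N2\psi(x/N,n/N)$. For real $a$ and $n$, define $\lambda_a(n)$ by
\[
\lambda_a(n)-\varphi(\lambda_a(n),n)=a .
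\]
The function $\varphi$ is nonnegative and $\frac12$-Lipschitz. So $\lambda_a$ is $1$-Lipschitz, $\lambda_a\geq a$, and $\frac23\leq\lambda_{a+1}-\lambda_a\leq2$. For $a\in\mathcal X$, let $b^a$ be the random path based at $a$ that equals $\lfloor\lambda_a\rfloor$ at the checkpoints. It is within distance $2$ of the linear interpolation of $\lambda_a$ between checkpoints. Hence each point $(x,n)$ lies on $O(1)$ of the paths $b^a$.

By (\ref{eqn:pinsker}) and (\ref{eqn:match}), the quantity $\Phi_n$ for the path $b^a$ differs from
\[
\Psi_n^a=(b^a_n-b^a_{n-1})\,s(\rho_n^+)-q(\rho_n^+)+q(\rho_n^-)
\]
by at most $O(\varepsilon)+\kappa|J_n^+-j(\rho_n^+)|+\kappa|J_n^--j(\rho_n^-)|$. Sum Proposition~\ref{prop:balance} over $a$. Using (\ref{eqn:oneblock}), the choice of $K$, and the bounded overlap of the paths, we get
\begin{equation}\label{eqn:sumpaths}
\EE\sum_{a\in\mathcal X}\sum_n\Psi_n^a\leq O(\kappa\sqrt\varepsilon)\,|\mathcal X|\,T .
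\end{equation}

Extend $\rho$ to real arguments by $\rho(x,n)=\rho(\lfloor x\rfloor,\lceil n\rceil)$. Let $a'\in[a,a+1]$, and consider the interval between two consecutive checkpoints. On it, $b^a$ and $\lambda_{a'}$ stay within $O(L)$ of each other, both have variation at most $L$, and their total increments differ by $O(1)$. By slow variation,
\[
\sum_n\big((b^a_n-b^a_{n-1})\,s(\rho_n^+)-q(\rho_n^+)\big)=\int_{n_0}^{n_1}\big(\lambda_{a'}'\,s(\rho)-q(\rho)\big)\,dn+O(\varepsilon T),
\]
where $\rho$ is evaluated at $(\lambda_{a'}(n),n)$. Integrate over $a'$, sum over $a$, and substitute $x=\lambda_{a'}(n)$. Then $da'=(1-\partial_x\varphi)\,dx$ and $\lambda'_{a'}=\partial_n\varphi/(1-\partial_x\varphi)$. The integral becomes
\[
\iint\big(s(\rho)\,\partial_n\varphi+q(\rho)\,\partial_x\varphi-q(\rho)\big)\,dx\,dn .
\]
Its last term cancels the sum of the terms $q(\rho_n^-)$ in (\ref{eqn:sumpaths}), up to $O(\ell T)$. After rescaling we conclude that
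\[
\limsup_N\EE\,\mathcal D_{N,\ell}(\Omega)\leq O(\kappa\sqrt\varepsilon)\,|\Omega| .
\]
Since $\ell\geq1/\varepsilon$ and $\kappa\sqrt\varepsilon\to0$ as $\varepsilon\to0$, the theorem follows.
\end{proof}

\section{Convergence to the entropy solution}

In this section, we identify the limit of the height function and prove Theorem~\ref{thm:main}.

We use the following standard facts about the equation
\begin{equation}\label{eqn:HJ}
\partial_tg+f(\partial_xg)=0,\qquad g(x,0)=\int_0^xr_0 ,
\end{equation}
where $f$ is the convex function on $\R$ given by (\ref{eqn:flux}); see \cite{CrandallLions,KarlsenRisebro,DOW}. There is exactly one Lipschitz viscosity solution on $\R\times[0,\infty)$, and its derivative $\partial_xg$ is the entropy solution of (\ref{eqn:euler}). A Lipschitz function with $\partial_tg+f(\partial_xg)\leq0$ almost everywhere is a viscosity subsolution. It is a supersolution if $\partial_t\zeta+f(\partial_x\zeta)\geq0$ at every local minimum of $g-\zeta$ with $t>0$, for every smooth $\zeta$.

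Put $h(x,y)=g(x,x+y)$, so that $\partial_xg=\partial_xh-\partial_yh$ and $\partial_tg=\partial_yh$, and let
\[
\Gamma=\{(\rho,-j(\rho)):0\leq\rho\leq2\}.
\]
By (\ref{eqn:pair}), the expression $\partial_tg+f(\partial_xg)$ vanishes when $\nabla h\in\Gamma$. By convexity, it is nonpositive when $\nabla h$ lies in the convex hull of $\Gamma$.

The next lemma uses the test functions of \cite{DOW}. Here they are built from the approximating sequence, so no strong convergence of the densities is needed.

\begin{lemma}\label{lem:viscosity}
Let $h_k$ be uniformly Lipschitz functions on a rectangle $\Omega$ that converge uniformly to $h$. Let $\rho_k:\Omega\to[0,2]$ be measurable, and assume that
\[
\iint_\Omega\big|\nabla h_k-(\rho_k,-j(\rho_k))\big|\to0,\qquad\sup_\psi\iint_\Omega\big(s(\rho_k)\,\partial_y\psi+q(\rho_k)\,\partial_x\psi\big)\to0,
\]
with $\psi$ as in the definition of $\mathcal D_{N,\ell}$. Then $\nabla h$ lies in the convex hull of $\Gamma$ almost everywhere. Moreover, if $\zeta$ is smooth and $h-\zeta$ has a local minimum at an interior point $P$, then $\nabla\zeta(P)\in\Gamma$.
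\end{lemma}
\begin{proof}
The first statement holds because $\nabla h$ is a weak limit of functions with values in $\Gamma$.

For the second, change $\zeta$ by a constant and a quadratic term so that $h-\zeta$ vanishes at $P$ and is at least $|\cdot-P|^2$ on a disc in $\Omega$ around $P$. Fix a small $\delta>0$. Let $\psi_k=(\delta-h_k+\zeta)_+$ on this disc, and $\psi_k=0$ elsewhere. For large $k$, the set $A_k=\{\psi_k>0\}$ lies within distance $\sqrt{2\delta}$ of $P$, and its area is bounded below. The functions $\psi_k$ are then uniformly Lipschitz, and $\nabla\psi_k=(\nabla\zeta-\nabla h_k)\mathbf 1_{A_k}$ almost everywhere. The identity $\iint\nabla\psi_k=0$ and the assumptions give
\begin{gather*}
\iint_{A_k}(\rho_k-\partial_x\zeta)\to0,\qquad\iint_{A_k}(j(\rho_k)+\partial_y\zeta)\to0,\\
\limsup_k\iint_{A_k}\Big(s(\rho_k)\big(j(\rho_k)+\partial_y\zeta\big)-q(\rho_k)\big(\rho_k-\partial_x\zeta\big)\Big)\leq0 .
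\end{gather*}
Consider the distribution of $\rho_k$ under the normalized area on $A_k$. Let $\nu$ be a weak limit point of these distributions, as $k\to\infty$ and then $\delta\to0$. We obtain
\[
\nabla\zeta(P)=\int(\rho,-j(\rho))\,d\nu(\rho),\qquad\operatorname{Cov}_\nu(s,j)-\operatorname{Cov}_\nu(q,\rho)\leq0 .
\]
The difference of covariances is half of the $\nu\otimes\nu$-integral of the symmetric function
\[
\Xi(a,b)=\big(s(b)-s(a)\big)\big(j(b)-j(a)\big)-(b-a)\big(q(b)-q(a)\big).
\]
Since $q'=s'j'$, for $a<b$ we have
\[
\Xi(a,b)=-\frac12\int_a^b\!\!\int_a^b\big(s'(\alpha)-s'(\beta)\big)\big(j'(\alpha)-j'(\beta)\big)\,d\alpha\,d\beta .
\]
This is positive, because $s'$ is strictly decreasing and $j'$ is strictly increasing. Therefore $\nu$ is a point mass, and $\nabla\zeta(P)\in\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal E_N$ be the event in (\ref{eqn:main}). If the theorem fails, then $\log\mathbb P(\mathcal E_N)=o(N)$ along a subsequence, and Theorem~\ref{thm:second} applies along a further subsequence.

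Enumerate the rectangles as $\Omega_1,\Omega_2,\ldots$. For each $k$ we can choose integers $\ell_{k,1},\ldots,\ell_{k,k}\geq k$, and then $N_k\geq k\max_i\ell_{k,i}$, such that
\[
\sum_{i\leq k}\mathcal D_{N_k,\ell_{k,i}}(\Omega_i)
\]
has expectation less than $1/k$ conditionally on $\mathcal E_{N_k}$. Pick one trajectory in $\mathcal E_{N_k}$ for which this sum is less than $1/k$.

Interpolate its height function bilinearly, and rescale both the arguments and the values by $N_k$. The resulting functions $g_k$ are uniformly Lipschitz on $\R\times[0,\infty)$. Along a subsequence they converge locally uniformly to a Lipschitz function $g$, which has the initial value in (\ref{eqn:HJ}).

Fix $i$, and put $\ell=\ell_{k,i}$. Let $h_k$ be obtained from $h^\ell$ by the same interpolation and rescaling. Since $\ell/N_k\to0$, the functions $h_k$ converge uniformly on $\Omega_i$ to $h(x,y)=g(x,x+y)$. By (\ref{eqn:height}),
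\[
\nabla h_k=(\rho_{N_k},-J_{N_k})+O(1/\ell).
\]
Thus Lemma~\ref{lem:viscosity} applies on every $\Omega_i$. The interiors of these rectangles cover the half-plane $x+y>0$. The first conclusion of the lemma shows that $g$ is a subsolution of (\ref{eqn:HJ}), and the second shows that it is a supersolution. Hence $\partial_xg=r$.

Finally, $m_{N_k}(x,x';t)=g_k(x',t)-g_k(x,t)+O(1/N_k)$. Along our subsequence this converges to $\int_x^{x'}r(\cdot,t)$, uniformly on compact sets. This contradicts the choice of the trajectories in $\mathcal E_{N_k}$.
\end{proof}

The Borel--Cantelli lemma and Fubini's theorem now give the usual form of the hydrodynamic limit.

\begin{corollary}
For each $N$, let the initial carriers have the law $\mathbb P$ and be independent of the initial particles. Suppose that the particles almost surely have profile $r_0$, as is the case for product measures with a continuous density profile. Then, almost surely, $m_N(x,x';t)\to\int_x^{x'}r(\cdot,t)$ for all $x<x'$ and all $t\geq0$.
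\end{corollary}

\begin{example}
Let the negative half-line be fully packed and the positive half-line be empty. The entropy solution is a shock with speed $f(3)/3=1/3$. Let $\mathbf x$ be this configuration with typical carriers. Run the automaton for $N$ steps and apply the time reversal. By Theorem~\ref{thm:main}, the configurations $\Theta F^N\mathbf x$ have the profile that equals $0$ to the left of $-1/3$ and $3$ to the right of it. For this profile the entropy solution is a rarefaction fan, with speeds from $f'(0)=1/6$ to $f'(3)=4/9$. However, $F^N\Theta F^N\mathbf x=\Theta\mathbf x$, so these configurations still have a sharp step at time $N$. Thus exceptional initial states exist, as Loschmidt's objection requires. If the carriers of $\Theta F^N\mathbf x$ are resampled and its particles are left in place, the fan appears with probability exponentially close to one.
\end{example}

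\end{document}
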